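\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{remark}{\vskip6pt\noindent{\it Remark.}}{\hfill$\blacksquare$\vskip6pt}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\title{\sffamily Generalized complex structures on indefinite four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
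\maketitle

\begin{abstract}
We prove that every closed almost complex four-manifold with $b^+>1$ and $b^->0$ admits a generalized complex structure, integrable with respect to any prescribed closed 3-form. The structure is symplectic away from a single curve of self-intersection $-2$, along which it has a pole of high order. The construction of this curve also shows that bounded negativity fails for symplectic surfaces.
\end{abstract}

\tableofcontents

\section{Introduction}

A closed four-manifold with a complex or a symplectic structure is almost complex, but it is also far more special than that. Complex surfaces obey the Enriques--Kodaira classification, and K\"ahler and symplectic structures are detected by gauge theory \cite{DK,Taubes}. Generalized complex structures \cite{Hitchin03,Gualtieri} have the complex and symplectic ones as extreme cases, and a basic question is how much of this rigidity they retain. A generalized K\"ahler structure, which is a compatible pair of them, retains a great deal: the manifold is a complex surface and, in the even case, its instanton moduli spaces are again generalized K\"ahler \cite{Hitchin06,BCG}.

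Our purpose is to show that a single generalized complex structure behaves in the opposite way. We prove in Theorem~\ref{thm:main} that \emph{a closed, connected, oriented four-manifold with
\[
b^+\geq 2\qquad\text{and}\qquad b^-\geq 1
\]
admits a generalized complex structure if and only if it admits an almost complex structure}, both inducing the given orientation. There is no condition on the fundamental group or on the smooth structure, and the twisting 3-form may be chosen at will.

Cavalcanti and Gualtieri found the first generalized complex four-manifold which is neither complex nor symplectic \cite{CG07}, and showed that $m\CP^2\#n\overline{\CP}{}^2$ is generalized complex whenever it is almost complex \cite{CG09}. Many further families were obtained by torus surgeries and connected sums \cite{Torres,TY,GH,CKW}. The structures so produced are \emph{stable}, meaning that the divisor along which the type changes is reduced, with at worst normal crossings. Stability is a real restriction: Cavalcanti and Wensink have recently found almost complex four-manifolds with no stable structure and no structure of constant type \cite{CW}.

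We start from the adjunction formula for the type change divisor, which forces the smooth divisors in \cite[\S4.4]{BCG} to have genus one. If the divisor is instead a smooth curve $C$ of genus $g$ taken with multiplicity $\mu$, the formula reads
\[
(\mu-1)\,C^2=2-2g .
\]
Every genus is then allowed, provided $C^2$ is negative. We shall have $C^2=-2$ and $\mu=g$.

The construction has three parts. First, overtwisted contact topology gives a closed 2-form which is symplectic except in a torus-invariant region $V\cong T^2\times D^2$ inside a ball. This part follows the scheme used by Gay and Kirby for near-symplectic forms \cite{GK}; compare also \cite{EM}.

Second, we let the form acquire a pole along a symplectic surface $C$ which links $V$. The residue gives the tori in $V$ nonzero area, and the degeneracy can then be removed. The same mechanism makes Giroux torsion compatible with weak fillings \cite{NW}. The result is generalized complex if $C^2=-2$.

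The third part, and the main difficulty, is to find such a surface. A linking surface $Z$ can be built by extending the method of symplectic hats of Etnyre and Golla \cite{EG}. But it passes through a region supplied by an $h$-principle, and its square is positive and beyond our control. We therefore install in advance two symplectic surfaces $G$ and $E$ of square zero with $G\cdot E=-1$, placed so that, \emph{whatever $Z$ turns out to be}, a class
\begin{equation}\label{eq:class}
j[Z]+[E]+m[G]
\end{equation}
of square $-2$ has an embedded symplectic representative. This requires cancelling an unbounded number of negative double points within a fixed region. We do so in the braid group, using the displacement argument of Burago, Ivanov and Polterovich \cite{BIP}.

The method does not reach manifolds with $b^+\leq1$ or $b^-=0$, and it does not realize a prescribed homotopy class of almost complex structures.

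In Section~\ref{sec:gcs} we reduce the existence problem to a statement about closed 2-forms and symplectic surfaces. Section~\ref{sec:cob} contains the contact topology, and Section~\ref{sec:neg} the construction of negative surfaces. Section~\ref{sec:main} proves the theorem and ends with examples.

\section{Generalized complex structures with poles}\label{sec:gcs}

Let $M$ be a four-manifold with a closed 3-form $H$, and put $d^H=d+H\wedge$. Our conventions are those of \cite[\S2]{BCG}. A generalized complex structure is determined by its canonical line bundle in $\wedge^\bullet T^*_\CC M$. A line bundle arises in this way exactly when its local generators $\rho$ are pure spinors, satisfy $(\rho,\bar\rho)_{Ch}\neq0$, and have Courant involutive annihilator \cite{Gualtieri}. The last condition holds on any open set with a $d^H$-closed generator, and it passes to the closure. Multiplying by $e^B$, for a real 2-form $B$, replaces $H$ by $H-dB$, so only the class of $H$ matters for existence. A generalized complex manifold is always almost complex.

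\begin{lemma}\label{lem:pole}
Let $C\subset M$ be a closed surface and $\Phi$ a complex 2-form on $M\setminus C$ with symplectic imaginary part. Suppose that $C$ is a complex curve for some complex structure on a neighbourhood, and that there $\Phi=\Omega+i\omega$, where $\omega$ is smooth and closed, and $\Omega$ is a meromorphic 2-form without zeros and with a pole along $C$. Then the line spanned by $e^\Phi$ extends to a generalized complex structure on $M$, for $H=-d\Phi$, whose type changes along $C$.
\end{lemma}

\begin{proof}
The form $d\Phi$ is real and vanishes near $C$, and $d^He^\Phi=0$. Locally $\Omega=dz_1\wedge dz_2/f$ with $f$ holomorphic, and
\[
\rho=fe^\Phi=(f+dz_1\wedge dz_2)\wedge e^{i\omega}
\]
is a smooth, nowhere vanishing pure spinor. Along $C$ the pairing $(\rho,\bar\rho)_{Ch}$ is $\pm dz_1\wedge dz_2\wedge d\bar z_1\wedge d\bar z_2$. Elsewhere it is a nonzero multiple of $(\Im\Phi)^2$.
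\end{proof}

We now describe the degeneracy which our 2-forms will have. On $\CC^2$ put $\theta_k=\arg z_k$ and
\[
x=(|z_1|^2,|z_2|^2)=\varrho\,(\cos\varphi,\sin\varphi),\qquad 0\leq\varphi\leq\pi/2 .
\]
Fix a diffeomorphism $h:[0,\pi/2]\to[0,5\pi/2]$ equal to $\varphi$ near $0$ and to $\varphi+2\pi$ near $\pi/2$. Fix also a function $\psi(\varrho)$ equal to $0$ for $\varrho\leq1$ and to $1$ for $\varrho\geq2$, and set
\[
(\mu_1,\mu_2)=(1-\psi)\,x+\psi\,\varrho\,(\cos h(\varphi),\sin h(\varphi)).
\]

\begin{definition}
The \emph{Lutz ball} is $B=\{\varrho\leq3\}$ with the 2-form $d\lambda$, where $\lambda=\mu_1d\theta_1+\mu_2d\theta_2$.
\end{definition}

Near the two coordinate discs, $d\lambda$ is a flat K\"ahler form. Its square is positive outside the interior of a set $V=T^2\times R\subset B$, where $R$ is a closed disc in the open quadrant of the $x$-plane. The boundary of $B$ is convex. Its contact structure comes from the standard one by a full Lutz twist, so it is overtwisted and homotopic to the standard one as a plane field \cite[\S4.5]{Geiges}. Fix an orbit $T\subset V$ and the solid torus which it bounds,
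\[
T=\{|z_1|=a_1,\ |z_2|=a_2\},\qquad Q=\{|z_1|=a_1,\ |z_2|\leq a_2\}.
\]

\begin{theorem}\label{thm:flux}
Let $M$ be a closed oriented four-manifold with a closed 2-form $\omega$. Suppose that $(M,\omega)$ contains a Lutz ball, and that $\omega^2>0$ outside the interior of $V$. Let $C\subset M\setminus V$ be a closed, connected, embedded symplectic surface with $C^2=-2$, meeting $Q$ transversely in a cycle $\gamma$. Assume that
\begin{itemize}
\item[(a)] the map $H_1(C;\RR)\to H_1(M;\RR)$ is onto, with kernel of dimension at least three;
\item[(b)] this kernel contains a class $\delta$ with $\gamma\cdot\delta\neq0$.
\end{itemize}
Then for every closed 3-form $H$ there is an $H$-integrable generalized complex structure on $M$, of symplectic type on $M\setminus C$, whose type change divisor is $gC$, where $g$ is the genus of $C$.
\end{theorem}

\begin{proof}
We first choose the residue. Let $\iota_!:H^1(C;\RR)\to H^3(M;\RR)$ be the Gysin map, which is Poincar\'e dual to the map in (a). A generic $a\in\ker\iota_!$ has $\int_\gamma a\neq0$, by (b), and has three rationally independent periods. Choose $b$ with $\iota_!b=-[H]$. As $\gamma$ lies in a ball, its dual lies in $\ker\iota_!$, and by adding a multiple of it to $b$ we arrange that $\int_Ca\cup b>0$.

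Haupt's theorem \cite{Haupt,Kapovich} states that, in genus $g\geq2$, a class $a+ib$ with $\int_Ca\cup b>0$ whose periods do not form a lattice is represented by a holomorphic 1-form $\beta$, for some complex structure inducing the given orientation. Fix this complex structure, and a holomorphic line bundle $L$ of degree $-2$ with $L^{g-1}\cong TC$. By the symplectic neighbourhood theorem we may identify a neighbourhood of $C$ with a neighbourhood of the zero section of $L$, in such a way that $\omega$ is K\"ahler.

Let $z$ be a local coordinate on $C$, and $w$ the fibre coordinate for a local section of $L$ whose $(g-1)$-st power is $\partial_z$. The forms $w^{1-g}dz$ and $d\log w\wedge\beta$ do not depend on these choices. Hence
\[
\Omega=d(w^{1-g}dz)+d\log w\wedge\beta
\]
is a meromorphic 2-form near $C$. It has a pole of order $g$ along $C$, and no zeros in a small neighbourhood. If $\chi$ is a cutoff function supported there and equal to $1$ near $C$, integration over the fibres gives
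\begin{equation}\label{eq:gysin}
[d\chi\wedge\Omega]=-2\pi i\,\iota_!(a+ib)=-2\pi[H].
\end{equation}
In particular $d\chi\wedge\Im\Omega=d\zeta$ for a smooth form $\zeta$ on $M$. Since $C^2\neq0$, we can subtract a closed form from $\zeta$ so that it vanishes near $C$. Then $\eta=\chi\Im\Omega-\zeta$ is closed on $M\setminus C$ and equals $\Im\Omega$ near $C$. Stokes' theorem on $Q\setminus C$ gives
\[
\int_T\eta=\pm2\pi\int_\gamma a\neq0 .
\]
After adding an exact form supported near $V$, we may therefore assume that $\eta|_V=p\,d\theta_1\wedge d\theta_2$ for a constant $p\neq0$.

Near $C$ the form $\omega+\eps\eta$ is nondegenerate for every $\eps$, because its $(1,1)$-part is $\omega$. By compactness we can fix $\eps>0$ so that it is nondegenerate on the whole complement of $C$ and of the interior of $V$. Let $\nu$ be the pull-back to $V$ of a 2-form supported in the interior of $R$, chosen so that $\eta\wedge\nu\geq0$, with strict inequality wherever $\omega^2\leq0$. On $V$ the products $\omega\wedge\eta$, $\omega\wedge\nu$, $\eta^2$ and $\nu^2$ vanish, so
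\[
(\omega+\eps\eta+t\nu)^2=\omega^2+2\eps t\,\eta\wedge\nu .
\]
Thus $\omega'=\omega+\eps\eta+t\nu$ is symplectic on $M\setminus C$ for large $t$. Lemma~\ref{lem:pole} applies to
\[
\Phi=\frac1{2\pi\eps}\,(\eps\chi\Re\Omega+i\omega'),
\]
and $-d\Phi$ is cohomologous to $H$ by \eqref{eq:gysin}.
\end{proof}

\section{Symplectic cobordisms}\label{sec:cob}

We use \cite{Geiges,CE} as references for contact and Weinstein geometry. Contact structures are positive and cooriented, and transverse links are positively transverse. A surface is \emph{conical} where it is tangent to the Liouville field. We freely insert pieces of symplectization into a cobordism, rescaling the form above them. In a long enough piece, the trace of a transverse isotopy is an embedded symplectic surface with conical ends \cite[\S2.2]{EG}.

\subsection{Overtwisted boundaries}

\begin{theorem}[\cite{CE,Eliashberg}]\label{thm:flex}
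Let $W$ be a four-dimensional almost complex cobordism between closed connected 3-manifolds, built from $\partial_-W$ with handles of index $1$ and $2$. Let $\xi_\pm$ be overtwisted contact structures on $\partial_\pm W$, homotopic to the fields of complex tangencies. Then $W$ has a Weinstein structure inducing $\xi_-$ and $\xi_+$.
\end{theorem}

Indeed, \cite[Thm.~13.1]{CE} gives a flexible Weinstein structure in the given homotopy class which induces $\xi_-$. Its handles are attached in the complement of overtwisted discs, so its positive boundary is overtwisted. By \cite{Eliashberg}, that contact structure is isotopic to $\xi_+$.

Our cobordisms will be closed off by the following cap. Let $x_1,\dots,x_k$, $k\geq1$, be distinct points of a closed Riemann surface $\Sigma$, and give $L=\mathcal O(-x_1-\dots-x_k)$ a Hermitian metric of negative curvature. The connection form $\alpha$ is a contact form on the unit circle bundle $Y$. On
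\begin{equation}\label{eq:N}
N=\{|v|\geq1\}\subset\mathbb P(L\oplus\mathcal O),\qquad \omega=d\Big(\frac{|v|^2}{1+|v|^2}\,\alpha\Big),
\end{equation}
the form $\omega$ is K\"ahler, with concave boundary $Y$ and radial Liouville field. We identify $\Sigma$ with the section at infinity, so that $\Sigma^2=k$.

\begin{lemma}\label{lem:cap}
Let $X$ be obtained by attaching $l\geq1$ one-handles to the disc bundle of Euler number $k>0$ over a surface $\Sigma_0$. Then $X=W'\cup N$, where $N$ is the cap \eqref{eq:N} over a surface $\Sigma$ of genus $g(\Sigma_0)+l$ homologous to $\Sigma_0$, and $W'$ is a Weinstein cobordism, made of 2-handles, whose negative boundary is overtwisted.
\end{lemma}

\begin{proof}
Let $P\subset\Sigma$ be a subsurface of genus $l$ with connected boundary, and let $\gamma_1,\dots,\gamma_l\subset P$ be disjoint, homologically independent simple closed curves. Adding the pull-back of a closed 1-form to $\alpha$ changes the contact structure by an isotopy. So we may assume that the $\gamma_i$ have closed horizontal lifts, and we trivialize the bundle over $P$ so that these lifts are constant. They are Legendrian, and their contact framing is the product framing.

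Stabilize each lift once and perform contact $(+1)$-surgery on the resulting link. Such a surgery on a stabilized knot is overtwisted \cite{Ozbagci}, and it is undone by a Legendrian surgery \cite[Prop.~6.4.5]{Geiges}. This gives $W'$.

Smoothly, $W'\cup N$ is $N$ with 2-handles attached along the lifts with the product framing. Write the disc bundle over $P$ as $(P\times I)\times I$. The 2-handles replace $P\times I$ by the 3-manifold obtained by attaching 2-handles along the curves $\gamma_i\times\{1\}$. Turned upside down, this is $D^2\times I$ with $l$ one-handles. Hence $W'\cup N\cong X$.
\end{proof}

\subsection{Extending symplectic surfaces}

\begin{lemma}\label{lem:continue}
Let $W$ be a four-dimensional Weinstein cobordism with handles of index $1$ and $2$, and $K_-\subset\partial_-W$ a null-homologous transverse link. After inserting pieces of symplectization, there is an embedded symplectic surface in $W$, conical near the boundary, from $K_-$ to a null-homologous transverse link $K_+\subset\partial_+W$. It consists of annuli joining the components of $K_-$ to components of $K_+$, and of discs with boundary in $K_+$.
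\end{lemma}

\begin{proof}
It suffices to treat one handle. A transverse link which misses the attaching sphere is carried to the next level by the Liouville flow, and sweeps out symplectic annuli. It stays null-homologous if it bounds in the complement of the attaching sphere. For a 1-handle this is automatic.

For a 2-handle attached along $\Lambda$, the class of the link in the complement of $\Lambda$ is a multiple of the meridian. We cancel it by adding small unknots. Take a Darboux chart, disjoint from the link, with contact form $dz+x\,dy-y\,dx$ and with $\Lambda$ as the $x$-axis. The circle $\{r=\eps,\ z=0\}$ bounds a symplectic disc in the symplectization: lift the flat disc so that the symplectization coordinate $s$ increases with $r$ and the disc becomes conical at $r=\eps$. The symplectic form restricts to $d(e^sr^2)\wedge d\theta>0$.

The contactomorphism $(x,y,z)\mapsto(x,y+c,z+cx)$ carries this circle to
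\[
(\eps\cos\theta,\ c+\eps\sin\theta,\ c\,\eps\cos\theta).
\]
For $0<|c|<\eps$ this links the $x$-axis once, with a sign which changes with that of $c$. Using several disjoint charts, we can add any multiple of the meridian.
\end{proof}

For the standard sphere in $\CP^2$, the next statement is essentially the existence of projective hats \cite{EG}.

\begin{proposition}\label{prop:hat}
Let $K\subset Y$ be a null-homologous transverse link with at least two components. After a transverse isotopy, $K$ bounds connected embedded symplectic surfaces $A_1,A_2,\ldots$ in $N$, conical near $Y$, such that $[A_{i+1}]=[A_i]+[\Sigma]$ and each map $H_1(A_i)\to H_1(N)$ is onto.
\end{proposition}

\begin{proof}
The section of $L^*$ vanishing at the $x_i$ is a holomorphic function $f$ on $L$. Its argument defines an open book on $Y$, whose binding consists of the circles over the $x_i$. The Reeb flow rotates the fibres, so this open book supports the contact structure. By Pavelescu's theorem \cite{Pavelescu}, every transverse link is transversely isotopic to a braid in a supporting open book. So we may assume that $K$ misses the binding and that $\arg f$ increases along it, with total degree $d\geq2$.

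On $N$ the function $f$ is a pencil with base points $x_i\in\Sigma$. Fix $r>\max_Y|f|$ and put $\Delta=\{|c|\geq r\}\subset\CP^1$. Sending $(x,c)$ to the point over $x$ at which $f=c$ defines a holomorphic map
\[
\pi:\Sigma\times\Delta\longrightarrow N,
\]
which collapses each $\{x_i\}\times\Delta$ to a base point and is an embedding elsewhere. The cone $\{tv:v\in K,\ t\geq1\}$ is symplectic, and $f$ restricts to an orientation preserving local diffeomorphism on it. Over the circle $|c|=3r$ the cone is the graph of a loop in $\Sym^d\Sigma\setminus\mathcal D$, where $\mathcal D$ is the union of the discriminant and of the divisors $x_i+\Sym^{d-1}\Sigma$. Since $K$ is null-homologous and $\pi_1(\Sym^d\Sigma)=H_1(\Sigma)$, this loop is contractible in $\Sym^d\Sigma$. It is therefore a product of positive meridians of $\mathcal D$ and of their inverses.

The inverses are not needed. Choose a topological simple branched covering $\Sigma\to S^2$ of degree $d$, with the $x_i$ in distinct regular fibres. Its fibres form a sphere in $\Sym^d\Sigma$, which expresses the identity as a product of positive meridians. Each of the $k+1$ irreducible components of $\mathcal D$ occurs in this product, and the meridians of one component are all conjugate. So the inverse of any positive meridian is a product of positive meridians.

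We can thus continue the cone over $\{|c|\geq3r\}$ by a smooth map to $\Sym^d\Sigma$ which meets $\mathcal D$ transversely at smooth points, is holomorphic near those points, and is constant near $\infty$. The corresponding surface in $\Sigma\times\Delta$ is smooth. Its image under $\pi$, together with the truncated cone, is an immersed surface $A_0\subset N$ with boundary $K$. It is embedded away from the base points. It is a complex curve near the base points, near the branch points of $f|_{A_0}$, and near $\Sigma$.

Let $\nu\geq0$ be a 2-form on $\CP^1$, supported in $\Delta$ and positive for $|c|\geq2r$. Near each base point $f^*\nu$ has a plurisubharmonic potential with a logarithmic pole. Taking its regularized maximum with a very negative constant, we obtain a smooth, closed, semipositive $(1,1)$-form $\nu'$ on $N$. This form vanishes near $Y$, and equals $f^*\nu$ outside small balls in which $A_0$ is complex. For large $t$, the K\"ahler form $\omega+t\nu'$ is positive on $A_0$, and we use it from now on as the form on $N$.

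Finally, add to $A_0$ the curve $\Sigma$ and $i-1$ further members of the pencil near it. The union is connected, since every component of $A_0$ meets $\Sigma$, and its singularities are those of a reduced complex curve. Replacing each of them by a Milnor fibre gives $A_i$. This surface contains $\Sigma$ minus some discs, so its first homology maps onto that of $N$.
\end{proof}

\section{Symplectic surfaces of negative square}\label{sec:neg}

\subsection{Commutators of braids}

Let $\Br_d$ be the braid group, with generators $\sigma_1,\dots,\sigma_{d-1}$, and regard $\Br_p\subset\Br_d$ for $p\leq d$. We write $y_1\times\dots\times y_u$ for braids placed side by side. A \emph{layer of length $l$} is a product of positive half twists along $l$ disjoint arcs. The layers of a given length form a conjugacy class. The products of all the generators, each taken once in some order, are conjugate to one another, hence to $(\sigma_1\sigma_3\cdots)(\sigma_2\sigma_4\cdots)$. Each of them is thus a product of two layers.

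Three families of braids will occur.
\begin{enumerate}
\item[(1)] The full twist $\Theta_j=(\sigma_1\cdots\sigma_{j-1})^j$. It is a product of $2j$ layers in $\Br_j$, of total length $j(j-1)$.
\item[(2)] The braid $\Gamma_m=(\sigma_m\cdots\sigma_1)(\sigma_1\cdots\sigma_m)$, in which one strand encircles $m$ others. It is a product of four layers, of total length $2m$.
\item[(3)] The monodromy $\Pi_p\in\Br_{2p}$, around a large circle in the $z$-plane, of $p$ parallel parabolas $w^2=z-c_i$. Its conjugacy class does not depend on the distinct numbers $c_i$, and $\Pi_1=\sigma_1$.
\end{enumerate}
If $p=p_1+\dots+p_u$, then
\begin{equation}\label{eq:cluster}
\Pi_p\ \text{ is a product of conjugates, in }\Br_{2p},\text{ of }\ \Pi_{p_1},\dots,\Pi_{p_u}.
\end{equation}
To see this, group the $c_i$ into tight clusters of sizes $p_1,\dots,p_u$. Over a small disc around one cluster, the sheets of that cluster stay near $w=0$, while the others are unbranched and stay away from it.

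Write $x\sim_cy$ if $xy^{-1}$ is a product of $c$ commutators in $\Br_d$. The indices add when such relations are composed or multiplied, and conjugate elements satisfy $x\sim_1y$.

\begin{lemma}[Displacement, cf.\ \cite{BIP}]\label{lem:displace}
If $y_1,\dots,y_u\in\Br_p$ and $up\leq d$, then $y_1\cdots y_u\sim_1y_1\times\dots\times y_u$.
\end{lemma}

\begin{proof}
Put $z_i=y_{i+1}\cdots y_u$. The braids $z=z_1\times\dots\times z_{u-1}\times1$ and $z'=1\times z_1\times\dots\times z_{u-1}$ are conjugate, and $(y_1\cdots y_u)\,z'z^{-1}=y_1\times\dots\times y_u$.
\end{proof}

What matters in the next lemma is that the numbers nine and eight do not depend on $e$.

\begin{lemma}\label{lem:nine}
Fix integers $e,n\geq1$. For even $j$ put
\begin{equation}\label{eq:mq}
m=\tfrac12ej^2+n,\qquad q=ej+2n .
\end{equation}
If $j$ is large and $d\geq8m$, then any product of a conjugate of $\Pi_q$, a conjugate of $\Theta_j^e$ and a conjugate of $\Gamma_m^{-1}$ is a product of nine commutators in $\Br_d$.
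\end{lemma}

\begin{proof}
The braid $\Theta_j^e$ is a product of $2ej$ layers in $\Br_j$, and $2ej^2\leq d$. By Lemma~\ref{lem:displace}, it differs by one commutator from a layer of length $ej(j-1)$.

For $\Pi_q$ we displace twice. Let $u=\lceil\sqrt q\,\rceil$ and write $q=p_1+\dots+p_u$ with $p_i\leq u$. For large $j$ we have $2qu\leq d$, as the left side grows like $j^{3/2}$. By \eqref{eq:cluster} and Lemma~\ref{lem:displace}, $\Pi_q$ differs by one commutator from a conjugate of
\[
\Pi_{p_1}\times\dots\times\Pi_{p_u}\in\Br_{2q}.
\]
Each factor here is a product of at most $u$ half twists, again by \eqref{eq:cluster}, so this braid is a product of $u$ layers in $\Br_{2q}$. A second displacement shows that $\Pi_q$ differs by two commutators from a layer of length $q$.

Up to three commutators, the given braid is therefore a product of two layers and four inverse layers. The two layers have total length $q+ej(j-1)=2m$, and so do the four others. Since $d\geq8m$, we can replace five of the six factors by conjugates so that all $4m$ arcs become disjoint, at a cost of five commutators. The result is $xy^{-1}$, where $x$ and $y$ are layers of length $2m$. This is one more commutator.
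\end{proof}

\subsection{Braided triples}

Let $S$ be a compact oriented surface with connected boundary. A \emph{braided surface} over $S$ \cite{Rudolph} is an embedded surface in $S\times\CC$ which projects to $S$ as a branched covering. We require each branch point to have the form $(w-w_0)^2=z$, where $w$ is the fibre coordinate and $z$ is an oriented local coordinate in the interior of $S$.

If $S$ has genus $h$, a factorization of a braid into $h$ commutators and any number of positive half twists is the monodromy of a braided surface with that boundary. Any braided surface becomes symplectic, for a given product form, after $w$ is multiplied by a small enough constant. Indeed, it is complex near the branch points, and elsewhere the area form of $S$ dominates.

Fix three braided discs over a disc: $G_0$ of degree $8$, and $E_0$ and $Z_0$ of degree one. Choose them so that $Z_0$ is disjoint from the others, and $E_0$ meets $G_0$ in a single \emph{negative} transverse point. We also ask that this point and the seven branch points lie in distinct fibres, and that all ten sheets be constant over some small disc. In that disc, take the connected sum of the base with a closed surface of genus $10$, and extend the sheets as constants. From now on $S$ denotes the resulting base, and $G_S,E_S,Z_S$ the resulting braided surfaces. Each of them has connected boundary.

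\begin{definition}
Three connected embedded symplectic surfaces $G,E,Z$ in a symplectic four-manifold form a \emph{braided triple} if they are disjoint outside an embedded copy of $S\times\{|w|\leq r\}$, called the \emph{chart}, with the following properties. In the chart, the symplectic form is a constant multiple of $\nu+\frac i2dw\wedge d\bar w$, for an area form $\nu$ on $S$. The three surfaces meet the chart in $G_S,E_S,Z_S$, rescaled in the $w$-direction to lie in $|w|<r$. Finally, there is a collar $[0,1]\times\partial S$ with $\nu=ds\wedge dt$, over which the sheets are disjoint and unbranched and satisfy
\begin{equation}\label{eq:thin}
|w|,\ |w_s|,\ |w_t|<\tfrac12 .
\end{equation}
\end{definition}

\begin{theorem}\label{thm:neg}
Let $G,E,Z$ be a braided triple of closed surfaces with $G^2=E^2=0$ and $Z^2=e>0$. Let $n\geq1$, let $j$ be even and large, and define $m$ by \eqref{eq:mq}. Then the class \eqref{eq:class}, whose square is $-2n$, is represented by a connected embedded symplectic surface $C$. Outside the chart, $C$ is the disjoint union of $E$, of $m$ parallel copies of $G$, and of $j$ parallel copies of $Z$, one of which is $Z$ itself. The copies may be taken arbitrarily close to $G$ and $Z$.
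\end{theorem}

\begin{proof}
Choose a tubular neighbourhood $G\times D^2$ in which the parallel copies of $G$ are constant over the handles of $S$, and are the parabolas $(w-w_0)^2=z-c$ near the branch points. These local trivializations of the normal bundle extend because the rest of $G$ is connected and $G^2=0$. Take $m$ parallel copies close to $G$.

Similarly, choose a section of the normal bundle of $Z$ which is constant over the handles of $S$ and has a single zero, of the form $z^e$. Place this zero in the chart, away from the collar and from the other special fibres. Take $j$ distinct small multiples of the section, including zero. All of these surfaces are symplectic and satisfy \eqref{eq:thin}.

Their union with $E$ is embedded outside the chart, and has degree $d=8m+j+1$ over $S$. Its monodromy along the handles is trivial. So its boundary braid $\beta$ is a product of conjugates of the local monodromies. These are $\Pi_m$ at each branch point of $G$, then $\Theta_j^e$ at the zero of the section, and $\Gamma_m^{-1}$ where $E$ crosses the copies of $G$.

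For large $j$ we have $q\leq m$. By \eqref{eq:cluster}, one factor $\Pi_m$ is a product of a conjugate of $\Pi_q$ and positive half twists, and the other six are products of positive half twists. Reordering factors only conjugates them. Lemma~\ref{lem:nine} therefore gives
\[
\beta=[a_1,b_1]\cdots[a_9,b_9]\,[\sigma_1\cdots\sigma_{d-1},1]\cdot(\text{positive half twists}),
\]
where we have inserted a trivial tenth commutator. This factorization defines a braided surface over $S$, which we take to agree with the union over the collar. It is connected, because $\sigma_1\cdots\sigma_{d-1}$ permutes the sheets transitively.

Now multiply $w$ by a positive function $\tau\leq1$ on $S$, equal to $1$ near $\partial S$ and to a small constant outside the collar. On the collar we take $\tau=\tau(s)$ with $|\tau'|\leq2$, which is possible however small the constant is. If it is small enough, the surface lies in the chart and is symplectic outside the collar. Over the collar, the density of the symplectic form is
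\[
1+\tau^2\det(w_s,w_t)+\tau\tau'\det(w,w_t)>1-\tfrac14-\tfrac12,
\]
by \eqref{eq:thin}. This defines $C$. The homology class is unchanged because $H_2(S\times D^2)=0$, and its square is $ej^2-2m=-2n$.
\end{proof}

\subsection{A Weinstein domain}

We now place a braided triple in a domain with convex boundary. The surfaces $G$ and $E$ will be closed up by Lagrangian surfaces, which become symplectic after a small perturbation of the form, as in \cite{Gompf}.

\begin{lemma}\label{lem:U}
There is a link $\ell_G\cup\ell_E\subset S^3$, of linking number $-1$, with the following property. Let $P_G$ and $P_E$ be surfaces with connected boundary, of any sufficiently large genera. Let $U$ be obtained by attaching $P_G\times D^2$ and $P_E\times D^2$ to the four-ball along this link, with the framings for which both generators of $H_2(U)$ have square zero. Then $U$ has a Weinstein form $\omega$ and a closed 2-form $\kappa$ such that, for every small $t>0$, there is a braided triple $G,E,Z_U$ for $\omega+t\kappa$ in which:
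\begin{itemize}
\item[(a)] $G$ and $E$ are closed, of genera $g(P_G)+80$ and $g(P_E)+10$, and represent the two generators;
\item[(b)] $Z_U$ is $\omega$-symplectic, is independent of $t$ near $\partial U$ and on the support of $\kappa$, and ends conically on a null-homologous transverse knot in $\partial U$.
\end{itemize}
\end{lemma}

\begin{proof}
There is a symplectic surface $\widehat S\subset\CC^2$ of genus $10$ which is conical at infinity over a transverse knot: take a Milnor fibre of $z_1^2=z_2^{21}$ and make it conical as in \cite[\S2.1]{EG}. Identify $S$ with a compact core of $\widehat S$. The symplectic neighbourhood theorem gives a chart. Place $G_S,E_S,Z_S$ in it, and extend them as disjoint unbranched multisections over the annulus $\widehat S\setminus S$, conical at infinity. After shrinking in the normal direction they are symplectic and form a braided triple. At infinity they are the cones over a transverse link $\ell_G\cup\ell_E\cup\ell_Z$, whose linking numbers are the intersection numbers of the three surfaces.

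Within any neighbourhood, a transverse knot is transversely isotopic to the push-off of a Legendrian knot with any sufficiently negative Thurston--Bennequin number \cite{EFM}. Choose such knots $\Lambda_G,\Lambda_E$ with
\[
\mathrm{tb}(\Lambda_G)=\chi(P_G),\qquad \mathrm{tb}(\Lambda_E)=\chi(P_E),
\]
and extend the surfaces by the traces of the isotopies. Write the Liouville form of $\CC^2\setminus\{0\}$ as $e^s\alpha$. Near $\Lambda=\Lambda_G$ or $\Lambda_E$ we have $\alpha=dz-y\,dx$, where $\Lambda=\{y=z=0\}$ and the push-off is $\{y=-\eps,\ z=0\}$.

Attach the disc cotangent bundles of $P_G$ and $P_E$ to the ball $\{s\leq3\}$ along these Legendrian knots \cite[\S2]{EGL}. The result is a Weinstein domain, in which each cone over $\Lambda$ is closed up by a Lagrangian surface $P$. The class so formed has square $\mathrm{tb}(\Lambda)-\chi(P)=0$, so this domain is $U$. The cone over $\ell_Z$ flows to a transverse knot in $\partial U$, which is null-homologous because $\ell_Z$ has linking number zero with both knots $\Lambda$.

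Orient each Lagrangian surface by $ds\wedge dx$. Choose a closed form $\kappa$ which vanishes on $\{s\leq0\}$, is nonnegative on the two Lagrangian surfaces, and is positive on them outside $\{s<1\}$. It exists because $U$ retracts onto the union of the ball and these surfaces. Fix $t>0$ so small that $\omega+t\kappa$ is symplectic, and is positive on the cone over $\ell_Z$.

By the Liouville flow we may assume that the triple is conical for $s\geq s_0$, with $s_0$ as negative as we like. Replace the cone over each push-off by
\[
\{y=-e^{-s}u(s),\ z=0\},
\]
followed by the Lagrangian surface. Here $0\leq u\leq\eps e^s$, with $u=\eps e^s$ near $s_0$, $u'>0$ for $s\leq1$, and $u=0$ for $s\geq2$. By taking $s_0$ very negative we can make $u$ arbitrarily $C^1$-small on $[0,2]$. On this annulus $\omega$ restricts to $u'\,ds\wedge dx$. We may choose $\kappa$ to have the form $k(s)\,ds\wedge dx$ near $[0,2]\times\Lambda$, with $k\geq0$ and $k>0$ on $[1,2]$. Then $\omega+t\kappa$ restricts to $(u'+tk)\,ds\wedge dx$, which is positive. This completes the closed symplectic surfaces $G$ and $E$.
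\end{proof}

\begin{corollary}\label{cor:bn}
There is a closed symplectic four-manifold which contains, for every $n\geq1$, a connected embedded symplectic surface of self-intersection $-2n$.
\end{corollary}

\begin{proof}
In the proof above, close up $\ell_Z$ as well, with self-intersection $1$. The resulting Weinstein domain embeds in a closed symplectic manifold \cite{EH}. Its intersection form is nondegenerate, so $\kappa$ extends to a closed form on this manifold. Fix a small $t$ and apply Theorem~\ref{thm:neg}.
\end{proof}

\begin{remark}
The corresponding boundedness question for curves on complex surfaces is the bounded negativity conjecture, see \cite{Bauer}. The surfaces of Corollary~\ref{cor:bn} are not claimed to be holomorphic for a common almost complex structure, so they say nothing about that conjecture.
\end{remark}

\section{The existence theorem}\label{sec:main}

\begin{theorem}\label{thm:main}
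Let $M$ be a closed, connected, almost complex four-manifold with $b^+\geq2$ and $b^-\geq1$, and let $H$ be any closed 3-form on $M$. Then $M$ admits an $H$-integrable generalized complex structure of even type, inducing the same orientation. It has symplectic type outside a connected smooth surface of self-intersection $-2$.
\end{theorem}

A simply connected closed four-manifold is almost complex exactly when $b^+$ is odd. If it is positive definite, it is homeomorphic to a connected sum of projective planes, by the theorems of Donaldson and Freedman \cite{GS}. So we obtain the following statement about the manifolds on which Donaldson's polynomial invariants are defined.

\begin{corollary}
Every closed, simply connected, smooth four-manifold with $b^+$ odd and greater than one is generalized complex, except possibly when it is homeomorphic to a connected sum of copies of $\CP^2$.
\end{corollary}

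We prove Theorem~\ref{thm:main} in the next two subsections.

\subsection{Decomposing the manifold}

By the classification of indefinite unimodular forms, there are classes $[G],[E],[\Sigma]\in H_2(M;\ZZ)$ with
\[
G^2=E^2=0,\quad G\cdot E=-1,\quad \Sigma\cdot G=\Sigma\cdot E=0,\quad \Sigma^2=k>0 .
\]

\begin{lemma}\label{lem:chern}
There are almost complex structures on $M$ for which $c_1\cdot G$, $c_1\cdot E$ and $c_1\cdot\Sigma$ are simultaneously as negative as we like.
\end{lemma}

\begin{proof}
By Wu's theorem \cite[\S1.4]{GS}, the first Chern classes of almost complex structures are the integral lifts of $w_2$ with square $2\chi+3\sigma$. Let $c_0$ be one, and write $c_0\cdot G=-2x_0$ and $c_0\cdot E=-2y_0$. For integers $x,y,s$, the class
\[
c=c_0+2(y-y_0)[G]+2(x-x_0)[E]-4s[\Sigma]
\]
has $c\cdot G=-2x$, $c\cdot E=-2y$ and $c\cdot\Sigma=c_0\cdot\Sigma-4ks$. It satisfies $c^2=c_0^2$ exactly when
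\[
xy=p(s):=2ks^2-(c_0\cdot\Sigma)s+x_0y_0 .
\]
Take $x=p(s_0)$ for a large $s_0$. Then take $s\equiv s_0\pmod x$ much larger, and $y=p(s)/x$.
\end{proof}

\begin{lemma}\label{lem:decompose}
There is a surface $\Sigma_0$ in the class $[\Sigma]$ with the following property. Whenever each of $g(P_G)$, $g(P_E)$ and $l$ exceeds a fixed bound, there is a smooth decomposition
\[
M=U\cup W\cup X,
\]
with $U$ as in Lemma~\ref{lem:U} carrying the classes $[G]$ and $[E]$, with $X$ as in Lemma~\ref{lem:cap}, and with $W$ built from $\partial U$ by handles of index $1$ and $2$.
\end{lemma}

\begin{proof}
Represent the three classes by connected embedded surfaces, and remove cancelling intersections by tubing. The only intersection left is a negative point between the first two. Take two concentric small balls around it. The negative Hopf link on the outer sphere has the same linking number as $\ell_G\cup\ell_E$, placed on the inner sphere. Tubing again, we join the two links by two disjoint connected surfaces. A regular neighbourhood of the inner ball and of the resulting surfaces $P_G,P_E$ is a copy of $U$, for some pair of genera, disjoint from the third surface $\Sigma_0$.

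The complement of $U$ is obtained from a tubular neighbourhood of $\Sigma_0$ by attaching handles of index $1$, $2$ and $3$. Let $X$ be the union of this neighbourhood and the 1-handles. The remaining handles, turned upside down, form $W$.

We can increase $l$ by creating cancelling pairs of 1- and 2-handles. We can increase either genus by adding an unknotted handle to the surface inside a small ball. The old domain $U$ is then, up to isotopy, the new one together with neighbourhoods of two dual compressing discs. So $W$ gains two 2-handles, and $X$ is unchanged.
\end{proof}

\subsection{The type change curve}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Give $U$ and $X=W'\cup N$ the symplectic forms of Lemmas~\ref{lem:U} and~\ref{lem:cap}. By the adjunction formula, their first Chern classes take the values
\[
2-2(g(P_G)+80),\qquad 2-2(g(P_E)+10),\qquad k+2-2(g(\Sigma_0)+l)
\]
on $G$, $E$ and $\Sigma$. These are arbitrary sufficiently negative integers of the correct parities. By Lemma~\ref{lem:chern}, we may choose the decomposition and an almost complex structure $J$ on $M$ so that they are the values of $c_1(J)$.

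Both $U$ and $X$ are homotopy equivalent to 2-complexes with torsion-free $H^2$. On such a manifold two almost complex structures with the same $c_1$ are homotopic, since the only obstruction lies in $H^2$ and its double is the difference of the Chern classes. So we may take $J$ compatible with both symplectic forms.

Join a Lutz ball $B$ to $U$ by a Weinstein 1-handle, attached away from $\partial Z_U$ and from the coordinate circles. This does not change $U$ smoothly, nor the homotopy class of the plane field on its boundary, but it makes the boundary overtwisted. The boundary of $X$ is overtwisted too, so Theorem~\ref{thm:flex} applies to $W$. Gluing gives a closed 2-form $\omega$ on
\[
M=(U\,\natural\,B)\cup(W\cup W')\cup N,
\]
with $\omega^2>0$ outside the interior of $V\subset B$. Seen from $N$, all the other handles have index at least two. Hence $H_1(N)\to H_1(M)$ is onto.

Next we construct $Z$. Begin with $Z_U$ and with the two coordinate discs of $B$, whose intersection at the origin we smooth in a small ball. Their boundary is a null-homologous transverse link. Continue them through $W\cup W'$ by Lemma~\ref{lem:continue}. Then add the trace of a transverse isotopy and close up with a surface $A_i$ from Proposition~\ref{prop:hat}, using the form on $N$ constructed there. We obtain a closed, connected, embedded symplectic surface $Z\subset M\setminus V$. Since $\Sigma^2>0$, we have $Z^2>0$ for large $i$.

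The surface $Z$ meets the solid torus $Q$ transversely, in the circle $\gamma_0=\{|z_1|=a_1,\ z_2=0\}$. This circle is the core of an annulus in $Z$ whose two ends lie on the connected surface $A_i$. So the union of this annulus and $A_i$ contains a cycle $\delta$ with $\gamma_0\cdot\delta=1$. As $H_1(A_i)\to H_1(M)$ is onto, we can add a cycle in $A_i$ to make $\delta$ null-homologous in $M$. Both $\delta$ and $A_i$ are disjoint from $U$.

The classes $[G]$ and $[E]$ are independent in $M$, so the form $\kappa$ of Lemma~\ref{lem:U} extends to a closed form on $M$, which we may take to vanish on $B$. Replace $\omega$ by $\omega+t\kappa$, for $t>0$ so small that it is still nondegenerate outside the interior of $V$ and positive on $Z$. Now $G,E,Z$ form a braided triple in $M\setminus V$, with chart in $U$.

Theorem~\ref{thm:neg}, with $n=1$, gives a connected symplectic surface $C\subset M\setminus V$ with $C^2=-2$. It contains $Z\setminus U$, hence both $A_i$ and $\delta$. Therefore $H_1(C)\to H_1(M)$ is onto. The kernel has dimension at least three for large $j$, because the genus of $C$ grows with $j$. Finally, $\gamma=C\cap Q$ consists of one copy of $\gamma_0$ on each parallel copy of $Z$, and $\delta$ meets only the original one. So $\gamma\cdot\delta=\pm1$, and Theorem~\ref{thm:flux} completes the proof.
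\end{proof}

\begin{remark}
The hypotheses on $b^\pm$ enter only through the classes $[G]$, $[E]$ and $[\Sigma]$. The first two supply the negativity. The third closes up the linking surface away from them, and makes the set of solutions in Lemma~\ref{lem:chern} infinite. A positive definite manifold has no curve of negative square, so no structure of the kind constructed here can exist on it.
\end{remark}

\subsection{Examples: connected sums and hyperbolic manifolds}

For an indefinite four-manifold, being almost complex is equivalent to $b^+-b_1$ being odd, that is, to $\chi+\sigma\equiv0\pmod4$ \cite[\S1.4]{GS}. The hypotheses of Theorem~\ref{thm:main} thus depend only on $b_1$ and $b^\pm$.

Let $M$ be the connected sum of an odd number, at least three, of closed simply connected symplectic four-manifolds, not all definite. Its Seiberg--Witten invariants vanish, so it is not symplectic \cite{Taubes}. It is not complex either, since a simply connected compact complex surface is K\"ahler. By Theorem~\ref{thm:main} it is generalized complex, whether or not the summands contain tori on which to perform surgery.

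The manifolds $n\CP^2\#m\overline{\CP}{}^2\#l(S^1\times S^3)$ and $n(S^2\times S^2)\#l(S^1\times S^3)$, with $n-l$ odd, are shown in \cite{CKW} to be generalized complex when their Euler characteristic is nonnegative. For $n\geq2$ and $m\geq1$, the condition on the Euler characteristic is not needed.

Lastly, a closed oriented hyperbolic four-manifold has signature zero, so that $b^+=b^-=\chi/2-1+b_1$. It is therefore generalized complex whenever its Euler characteristic is divisible by four and at least eight.

\end{document}
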